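\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem*{thm*}{Theorem}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[Fake projective spaces]{Fake projective spaces: Fujita's conjecture in large even dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Fano manifolds whose integral cohomology ring is that of the complex projective space. Fujita conjectured in 1980 that $\PP^n$ is the only one. We prove this in every sufficiently large even dimension. It follows that in these dimensions $\PP^n_{\RR}$ is the only smooth projective rational real variety with this cohomology ring, and that in every large dimension no fake affine space can be completed by a smooth divisor. The proof is of arithmetic nature and uses the recent zero-free half-plane for Dedekind zeta functions.
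\end{abstract}
\maketitle

\section*{Introduction}

A smooth complex variety with the homology of a point need not be an affine space, and a projective manifold with the Betti numbers of $\PP^n$ need not be a projective space. Dubouloz and Mangolte \cite{DM} compared these two phenomena for surfaces defined over $\RR$. They found many acyclic affine models of $\RR^2$ other than $\mathbb{A}^2_{\RR}$, whereas $\PP^2_{\RR}$ is the only projective model of $\RR\PP^2$ with minimal topology. In higher dimension, the basic question is already open over $\CC$: does the topology single out $\PP^n$, at least among rational or uniruled varieties?

By theorems of Hirzebruch--Kodaira \cite{HK} and Yau \cite{Yau}, a compact K\"ahler manifold homeomorphic to $\PP^n$ is isomorphic to it. The proof starts from the knowledge of the Pontryagin classes, and these are not determined by the homotopy type. Fujita \cite{Fu} nevertheless conjectured that \emph{a Fano manifold with the integral cohomology ring of $\PP^n$ is isomorphic to $\PP^n$}. This is the strongest of his three conjectures on the subject. The other two predict that a manifold containing a smooth divisor with contractible, respectively acyclic, complement is a projective space. The first statement was established for $n\leq5$ by Fujita and for $n=6$ by Libgober and Wood \cite{LW}, see the survey \cite{De}. Li and Peternell \cite{LP} recently proved the other two for $n\not\equiv3 \pmod 4$.

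The main result of this paper is the following (Theorem \ref{thm:main}).

\begin{thm*}
There is an integer $n_0$ such that every Fano manifold of even dimension $n\geq n_0$ whose integral cohomology ring is isomorphic to that of $\PP^n$ is isomorphic to $\PP^n$.
\end{thm*}

Since a manifold or its divisor has even dimension, the two other conjectures follow in all dimensions $n>n_0$ (Corollary \ref{cor:cell}). We also obtain their real counterparts (Corollary \ref{cor:real}).

In low dimension, the conjecture is proved by solving the Riemann--Roch equations in the Chern numbers. We proceed differently. We first bound the Hilbert function from above (Propositions \ref{prop:RR} and \ref{prop:small}). These bounds show that, among certain formal roots of the Pontryagin class, only a power of $\log n$ have size comparable to $n$. On the other hand, the tangent bundle is a combination of line bundles in $K$-theory, which imposes congruences of Schwarzenberger type on these roots.

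In a second step, we play the two facts against each other by means of Hankel determinants, in the tradition of the rationality criteria of Borel and P\'olya. The large roots are governed by an integer polynomial which splits modulo too many primes to have irrational zeros. At this point we need the zero-free half-plane for Dedekind zeta functions proved in the preprint of Cureton and Thorner \cite{CT}, following \cite{OAI}. The outcome is that the $\hat A$-class is given by a cyclotomic product of controlled shape (Theorem \ref{thm:structure}). Finally, we show that the signature of such a class equals $1$ only when the product is trivial.

We make no attempt to compute $n_0$. The conjecture on Fano manifolds remains open in odd dimension, where the signature is not available (see \S\ref{sub:odd}).

\tableofcontents

\section{Preliminaries}

\subsection{Conventions}
Unless otherwise stated, $X$ is a complex Fano manifold of dimension $n=2m$ with $H^*(X;\ZZ)\simeq H^*(\PP^n;\ZZ)$ as graded rings, and $n$ is large. We let $H$ be the ample generator of $\mathrm{Pic}(X)=H^2(X;\ZZ)$. So $H^n=1$ and $-K_X=rH$ with $r\geq1$.

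The letter $C$ denotes an absolute constant, and $L$ denotes a quantity $(\log n)^C$. Both may change from one occurrence to the next. All the $O$ and $o$ estimates are uniform in $X$. We write $\|f\|$ for the sum of the absolute values of the coefficients of a polynomial $f$, and $[y^i]f$ for the coefficient of $y^i$ in a power series $f$.

Let $\Phi_k$ be the cyclotomic polynomials. We set
\[
s=4\sinh^2(z/2),\qquad \varphi_1(z)=\frac{\sinh(z/2)}{z/2},\qquad
\varphi_k(z)=e^{-z\deg\Phi_k/2}\,\frac{\Phi_k(e^z)}{\Phi_k(1)}\quad(k\geq2),
\]
so that $\varphi_1(jz)=\prod_{k\mid j}\varphi_k(z)$ and $\varphi_1(z)=\prod_{a\geq1}(1+z^2/4\pi^2a^2)$.

\subsection{Hilbert series and characteristic classes}
By Kodaira vanishing,
\[
\mathcal H(t)=\sum_{k\geq0}h^0(X,kH)\,t^k=\frac{h(t)}{(1-t)^{n+1}},\qquad h\in\ZZ[t],\quad h(0)=h(1)=1 .
\]
By Serre duality, $h$ is palindromic of degree $d=n+1-r$, and $d$ is even because $h(1)$ is odd. Hence
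\[
g(z)=e^{dz/2}h(e^{-z})
\]
is an element of $1+s\ZZ[s]$, of degree $d/2\leq m$ in $s$. If $g=1$ then $r=n+1$, and $X\simeq\PP^n$ by \cite{KO}. Our goal is thus to prove that $g=1$.

For an even power series $\omega(z)$ with $\omega(0)=1$, we define a power series $\Psi_\omega(y)$ by
\[
\Psi_\omega(y)=\omega(z)^2/\omega(2z),\qquad y=-\tanh^2(z/2).
\]

\begin{lem}\label{lem:char}
The following hold:

1) There are integers $a_1,\dots,a_n$ such that $g(z)=\prod_j\varphi_1(jz)^{a_j}+O(z^{n+2})$.

2) If $\omega=g+O(z^{n+2})$, then
\begin{equation}\label{eq:sign}
(-1)^m[y^m]\frac{\Psi_\omega}{1+y}=\sum_{i=0}^m(-1)^i[y^i]\Psi_\omega=1 .
\end{equation}
\end{lem}

\begin{proof}
Identify $H^*(X;\QQ)$ with $\QQ[z]/(z^{n+1})$, where $z=c_1(H)$. We have $\binom{n+k}{n}=[z^n]\,e^{(k+(n+1)/2)z}\varphi_1^{-n-1}$, so that $\chi(kH)=[z^n]\,e^{(k+r/2)z}\varphi_1^{-n-1}g$ for every $k$. By Riemann--Roch,
\[
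\hat A(X)=\varphi_1^{-n-1}g .
\]
The cohomology of $X$ is torsion free and generated by $z$, so the topological $K$-group of $X$ is generated by the line bundles $jH$, $0\leq j\leq n$. Writing $T_X$ in this basis gives 1).

By the signature theorem, the signature of $X$ is $2^n[z^n]\,\hat A(z)^2/\hat A(2z)$. This is the residue at $0$ of $\frac12\coth^{n+1}(z/2)\,\Psi_\omega\,dz$, which becomes the left side of \eqref{eq:sign} in the variable $\tanh(z/2)$. On the other hand, the signature equals $H^n=1$.
\end{proof}

For $k\geq3$, $\varphi_k$ is the product of the functions $(\cosh z-\cos\theta)/(1-\cos\theta)$, where $\theta\in(0,\pi)$ runs through the arguments of the primitive $k$-th roots of unity. Such a factor contributes to $\Psi$ the \emph{elementary factor}
\begin{equation}\label{eq:psi}
\psi_\theta=\frac{(1-\alpha y)^2}{1-(2+4\alpha)y+y^2}=\frac{(1-\alpha y)^2}{(1-\beta y)(1-y/\beta)},\qquad \alpha=\cot^2\frac\theta2,\quad\beta=\cot^2\frac\theta4>4\alpha .
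\end{equation}
Its first coefficients are $1$, $2(1+\alpha)$ and $3(1+\alpha)(1+3\alpha)$. Each of the next ones is at least $1+4\alpha$ times the previous one. In particular, the coefficients of $\psi_\theta$ are strictly increasing.

\subsection{Primes of degree one}
By \cite[Theorem 1.1]{CT} (see also \cite{Liu}), the Dedekind zeta function of any number field $\mathbf K$ has no zero with real part greater than $31/32$. Inserted in the explicit formula of \cite{LO} (compare \cite{FSW}), this gives, with an absolute implied constant,
\[
\sum_{N\mathfrak p\leq x}\log N\mathfrak p\leq x+O\bigl(x^{99/100}(\log|D_{\mathbf K}|+[\mathbf K:\QQ])\bigr).
\]
Let $\rho_{\mathbf K}(p)$ be the number of primes of $\mathbf K$ of norm $p$. If $[\mathbf K:\QQ]\leq L$ and $\log|D_{\mathbf K}|\leq L$, partial summation yields
\begin{equation}\label{eq:primes}
\sum_{n^{1/4}<p\leq n^{1/2}}\rho_{\mathbf K}(p)\frac{\log p}{p}\leq\frac14\log n+O(1).
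\end{equation}
This is our only use of \cite{CT}. Any zero-free half-plane $\mathrm{Re}>1-\delta$ with $\delta>0$ independent of $\mathbf K$ would do.

\section{Upper bounds for the Hilbert function}

\subsection{Sections of large degree}
The next bound combines Helmke's approach to Fujita's freeness conjecture with the idea behind the Frobenius--Seshadri constants of \cite{MS}.

\begin{prop}\label{prop:RR}
There is an integer $W\leq Cn\log n$ such that for every ample line bundle $H$ on a complex projective manifold $X$ of dimension $n\geq2$,
\[
h^0(X,kH)\leq\frac{(k+W)^n}{n!}\,H^n\qquad\text{for all }k\geq0 .
\]
\end{prop}

\begin{proof}
We use the following output of Helmke's induction \cite{He}, as estimated by Ghidelli and Lacini \cite{GL}. For every $x\in X$ there is an effective $\QQ$-divisor $\Delta\sim_\QQ\tau H$, with $\tau\leq Cn\log n$, which is log canonical at $x$ and has $\{x\}$ as a log canonical center. (The bound in \cite{GL} is even $O(n\log\log n)$.) We take $W\geq\tau+1$.

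Let $cH$ be very ample. For small $\epsilon>0$, the divisor $(1-\epsilon)\Delta$ is klt at $x$, and it ceases to be klt when the ideal $\mm_x$ is added with coefficient $1/2c$. We thus obtain positive integers $a,b,l$ with $b+cl\leq(W-\frac12)a$, and a section $f\in H^0(X,bH)$, such that
\[
\mathrm{lct}_x(f)>1/a\geq\mathrm{lct}_x(f\mm_x^l).
\]
These conditions on $(x,f)$ are constructible. So for some fixed $a,b,l$, they hold on an irreducible family of pairs $(x,f)$ which dominates $X$.

Reduce this family modulo a general large prime $p$, and denote by $X_p$ the reduction of $X$ over $\overline{\mathbb F}_p$. Multiplier ideals reduce to test ideals \cite[Theorem 6.8]{HY}. After shrinking the family, each of its members therefore satisfies, for powers $q$ of $p$,
\[
(f\mm_x^l)^{\lceil q/a\rceil}\subset\mm_x^{[q]}\ \text{ for all }q,\qquad f^{\lceil q/a\rceil}\notin\mm_x^{[q]}\ \text{ for }q\gg0 .
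\]
For fixed $q$ the second condition is open. So for each large $q$, both hold for a dense set of points $x\in X_p$. At such a point, the product of $f^{\lceil q/a\rceil}$ by some monomial of degree less than $l\lceil q/a\rceil$ in local coordinates generates the socle of $\mathcal O_x/\mm_x^{[q]}$. Local coordinates are given by sections of $cH$. Multiplying further by a section which does not vanish at $x$, we see that the socle is generated by a section of $WqH$.

Trivialize $H$ generically and let $\mathbf F$ be the function field of $X_p$. We claim that $H^0(X_p,WqH)$ spans $\mathbf F$ over $\mathbf F^q$. Let $\lambda\colon\mathbf F\to\mathbf F^q$ be a linear form vanishing on it. On a small open set, choose \'etale coordinates $y_1,\dots,y_n$ such that the monomials $y^I$, $I\in\{0,\dots,q-1\}^n$, form a basis of $\mathcal O$ over $\mathcal O^q$, and such that $\lambda(\mathcal O)\subset\mathcal O^q$. The socle at $x$ is generated by $\prod_i(y_i-y_i(x))^{q-1}=\sum_Iy(x)^{q-1-I}y^I$. Hence the function $\sum_I\lambda(y^I)\,y^{q-1-I}$ vanishes on a dense set. So it is zero, and $\lambda=0$.

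Choose $q^n$ sections $\tau_j$ of $WqH$ which are linearly independent over $\mathbf F^q$. If the $\sigma_i$ form a basis of $H^0(X_p,kH)$, the products $\sigma_i^q\tau_j$ are linearly independent. Therefore $q^nh^0(X_p,kH)\leq h^0(X_p,(k+W)qH)$. We conclude by letting $q\to\infty$ and by semicontinuity.
\end{proof}

\subsection{Sections of small degree}
Here we use the successive minima of Ambro and Ito \cite{AI}, much as Balla\"y does in \cite{Ba}.

\begin{prop}\label{prop:small}
For every $k\geq1$, we have $h^0(X,kH)\leq(n+1)^{Ck\log n}$.
\end{prop}

\begin{proof}
Let $x\in X$ be very general. For $\tau\geq0$, let $B_\tau$ be the common zero locus of all the sections $\sigma\in H^0(X,kH)$, $k\geq1$, with $\ord_x\sigma>k\tau$. Put $\epsilon_i=\inf\{\tau:\dim_xB_\tau\geq i\}$ for $1\leq i\leq n$. Nonzero sections of $kH$ have order at most $k\epsilon_n$ at $x$, so it suffices to show that $\epsilon_n\leq C\log n$.

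By the differentiation lemma of \cite{EKL} (see \cite[\S3]{AI} and \cite[\S1]{Ba}), if $Z$ is an irreducible component of $B_\tau$ through $x$, then $\ord_Z\sigma\geq\ord_x\sigma-k\tau$ for every $\sigma\in H^0(X,kH)$.

Let $0<\tau<\epsilon_n$ be distinct from the $\epsilon_i$. Choose $Z$ of maximal dimension $j$, so that $j$ is the number of $\epsilon_i<\tau$, and let $\delta>0$ be small. Since $\dim_xB_{\epsilon_i-\delta}<i$, we can choose successively sections $\sigma_i\in H^0(X,k_iH)$, $i=n,\dots,j+1$, with $\ord_x\sigma_i>k_i(\epsilon_i-\delta)$, whose divisors meet properly near $x$. Intersect them in turn, discarding at each step the components which miss $x$. The resulting cycle has $H$-degree at most $\prod k_i$, and it contains $Z$ with multiplicity at least $\prod k_i(\epsilon_i-\delta-\tau)$. Since $H^j\cdot Z\geq1$, we get
\[
\sum_{\epsilon_i>\tau}\log(\epsilon_i-\tau)\leq0 .
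\]
Let $N(u)$ be the number of $\epsilon_i>u$. Integrating over $\tau\in[u,u+1]$ gives $N(u+3)\log2\leq N(u)-N(u+3)$. So $N$ decreases geometrically, and $\epsilon_n\leq C\log n$.
\end{proof}

\subsection{Formal roots}
The function $g$ is even and of exponential type, so it factors as $g(z)=\prod_\lambda(1+\lambda z^2/4\pi^2)$.

We call \emph{formal roots} the numbers $\eta=\lambda/a^2$, $a\geq1$. They are indexed by the pairs $(\lambda,a)$, and we give them the weights $c_\eta=\mu(a)$, where $\mu$ is the M\"obius function. For $f\in Y\CC[Y]$, we put
\[
U(f)=\sum_\eta c_\eta f(\eta).
\]
Taking logarithms in Lemma \ref{lem:char} 1) gives $\sum\lambda^k=\zeta(2k)\sum_ja_jj^{2k}$ for $1\leq k\leq m$. Since $U(Y^k)=\zeta(2k)^{-1}\sum\lambda^k$, this means that
\begin{equation}\label{eq:U}
U(f)=\sum_ja_jf(j^2)\qquad\text{whenever }\deg f\leq m .
\end{equation}

\begin{cor}\label{cor:roots}
We have $\sum_\eta\min(|\eta|,|\eta|^{1/2})\leq nL$. In particular, $|\eta|\leq(nL)^2$ for all $\eta$, and $\sum|\eta|\leq n^3$.
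\end{cor}

\begin{proof}
By Proposition \ref{prop:RR}, $h^0(X,kH)\leq\binom{k+W+n}{n}$. So $0<h(t)\leq t^{-W}$ for $0<t<1$. View $g$ as a polynomial $G$ in $\xi=2\sinh(z/2)$. For real $\xi$, we get $|G(\xi)|\leq(1+|\xi|)^{2W+n+1}$. The Poisson inequality in the two half-planes then gives
\[
\log|G(\xi)|\leq Cn\log n\cdot|\xi|\log(2+1/|\xi|)\qquad(\xi\in\CC).
\]
By Jensen's formula, $G$ has no zero with $|\xi|\leq n^{-2}$, and it has at most $nLR$ zeros with $|\xi|\leq R$. So $g$ has at most $nLR$ zeros with $|z|\leq R$ when $R\leq1$. The same holds for $R\geq1$ by periodicity. Thus the $i$-th largest $|\lambda|^{1/2}$ is at most $nL/i$, and the assertion follows by summing over $i$ and $a$.
\end{proof}

\section{Arithmetic structure of the Pontryagin classes}

The aim of this section is the following description.

\begin{thm}\label{thm:structure}
There are integers $e_k$, $k\geq1$, almost all zero, and a number $\Lambda$ with $\log n\leq\Lambda\leq L$, such that $\omega=\prod_k\varphi_k^{e_k}$ satisfies $\omega=g+O(z^{n+2})$ and the following hold:

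a) We have $e_k\geq0$ for $k>\Lambda$, and $\sum_{k>\Lambda}ke_k\leq nL$.

b) We have $|e_k|\leq e^L$ for $k\leq\Lambda$, and $\omega_0=\prod_{k\leq\Lambda}\varphi_k^{e_k}$ satisfies $|\log\omega_0|\leq nL$ on the disc $|z|\leq1/\Lambda$.
\end{thm}

We construct in \S\ref{sub:Q} an integer polynomial which accounts for the large formal roots. We determine its zeros in \S\ref{sub:zeros}, and we compare the result with $g$ in \S\ref{sub:compare}.

\subsection{An exact recurrence}\label{sub:Q}
For $k\geq1$, let
\[
P_k(Y)=\frac{2}{(2k)!}\prod_{i=0}^{k-1}(Y-i^2).
\]
We have $P_k(j^2)=\binom{j+k}{2k}+\binom{j+k-1}{2k}$. So by \eqref{eq:U}, $U(fP_k)$ is an integer whenever $f\in\ZZ[Y]$ and $k+\deg f\leq m$.

Put $k_0=\lfloor n/\log^2n\rfloor$, and note that $L^{k_0}=e^{o(n)}$. We say that a formal root is \emph{large} if $|\eta|\geq(k_0/100)^2$. By Corollary \ref{cor:roots}, the number $\nu$ of large roots is at most $L$. Let $k_0\leq k\leq m$. If $\eta$ is large, then $|P_k(\eta)|\leq L^k$. Otherwise
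\[
|P_k(\eta)|\leq\frac{2|\eta|\,(k-1)!^2}{(2k)!}\prod_{i\geq1}\Bigl(1+\frac{|\eta|}{i^2}\Bigr)\leq|\eta|\,4^{-k}e^{\pi k_0/100}.
\]
It follows that for every $f\in\CC[Y]$,
\begin{equation}\label{eq:est}
\Bigl|U(fP_k)-\sum_{\eta\text{ large}}c_\eta f(\eta)P_k(\eta)\Bigr|\leq\|f\|\,n^{2\deg f}\,2^{-k},\qquad|U(fP_k)|\leq\|f\|\,n^{3\deg f}L^k .
\end{equation}

\begin{lem}\label{lem:Q}
There is a primitive polynomial $Q\in\ZZ[Y]$ of degree $\ell\leq L$, with $\|Q\|\leq e^L$, such that $U$ vanishes on all the multiples of $QP_{k_0}$ of degree at most $m$, and such that the matrix $(U(Y^{i+j}P_{k_0}))_{0\leq i,j<\ell}$ is invertible.
\end{lem}

\begin{proof}
Put $U_0(f)=U(fP_{k_0})$ and $M_1=\lfloor k_0/(20\log n)\rfloor$. For $M\leq M_1$, let $D_M$ be the determinant of the integer matrix $(U_0(Y^{i+j}))_{0\leq i,j<M}$, with $D_0=1$. By \eqref{eq:est}, this matrix is the sum of a matrix of rank at most $\nu$ with entries bounded by $L^{k_0}$ and of a matrix with entries bounded by $2^{-k_0/2}$. So for $M\geq\nu$,
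\[
|D_M|\leq2^MM!\,L^{\nu k_0}\,2^{-(M-\nu)k_0/2}.
\]
Hence the largest $\ell\leq M_1$ with $D_\ell\neq0$ satisfies $\ell\leq L$.

Let $Q$ be the primitive polynomial of degree $\ell$, with positive leading coefficient, such that $U_0(Y^iQ)=0$ for $i<\ell$. The same then holds for all $i<M_1$. Indeed, if $i$ were the first exception, $D_{i+1}$ would be a nonzero multiple of $D_\ell\,U_0(Y^iQ)^{i+1-\ell}$.

By Siegel's lemma, the $\ell$ equations $U_0(Y^iQ_1)=0$, $i<\ell$, have a nonzero solution $Q_1\in\ZZ[Y]$ of degree at most $M_1/2$ with $\log\|Q_1\|\leq L+C\ell k_0(\log L)/M_1\leq L$. The remainder of $Q_1$ modulo $Q$ satisfies the same equations, so it is zero because $D_\ell\neq0$. Thus $Q$ divides $Q_1$, and Mahler's inequality gives $\|Q\|\leq2^\ell\|Q_1\|\leq e^L$.

It remains to show that $U(QP_k)=0$ for $k_0\leq k\leq m-\ell$. We know this for $k<k_0+\nu$. Let $\Pi=\prod_{\eta\text{ large}}(Y-\eta)$. Then $\Pi P_k$ is a linear combination of $P_k,\dots,P_{k+\nu}$ in which $P_{k+\nu}$ has coefficient $(2k+2\nu)!/(2k)!\geq1$. By \eqref{eq:est}, $|U(Q\Pi P_k)|<1$. So the integer $U(QP_{k+\nu})$ vanishes as soon as the $\nu$ preceding ones do, and we conclude by induction.
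\end{proof}

\subsection{Zeros of the recurrence}\label{sub:zeros}

\begin{lem}\label{lem:zeros}
We have $Q=\prod_{j\in J}(Y-j^2)$ for a set $J$ of distinct integers in $[k_0,nL]$.
\end{lem}

\begin{proof}
Let $\varpi\in\ZZ[Y]$ be an irreducible factor of $Q$, of degree $\kappa$ and leading coefficient $c>0$. Both $\|\varpi\|$ and $\|Q/\varpi\|$ are at most $e^L$. The linear form $V(f)=U(f\,(Q/\varpi)P_{k_0})$, considered on polynomials of degree at most $m-k_0-\ell$, factors through the field $\QQ[Y]/(\varpi)$. It is nonzero by the last assertion of Lemma \ref{lem:Q}. So $\Delta=\det(V(Y^{i+j}))_{0\leq i,j<\kappa}$ is a nonzero integer, and \eqref{eq:est} gives
\[
\log|\Delta|=o(\kappa n).
\]
Put $k_1=\lfloor m/2\rfloor$, $E=(2k_1)!/(2k_0)!$ and $\Xi=\prod_{k_0\leq i<k_1}(Y-i^2)$. Since $\Xi P_{k_0}=EP_{k_1}$, the matrix $(V(Y^{i+j}\Xi))_{0\leq i,j<\kappa}$ has entries in $E\ZZ$. Its determinant is the product of $\Delta$ by the norm of $\Xi$. Therefore
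\begin{equation}\label{eq:div}
c^{\,k_1-k_0}E^\kappa\quad\text{divides}\quad\Delta\prod_{k_0\leq i<k_1}\varpi(i^2).
\end{equation}

Let $\mathbf K$ be the field generated by a square root of a zero of $\varpi$, and suppose that $\mathbf K\neq\QQ$. Then $\varpi(x^2)$ is either irreducible, or of the form $\pm\varpi_1(x)\varpi_1(-x)$ with $\varpi_1$ irreducible of degree $\kappa\geq2$. The degree and the logarithm of the discriminant of $\mathbf K$ are at most $L$. Discard the primes, at most $L$ in number, which divide $c$ or the discriminant of $\varpi(x^2)$. Modulo any other prime $p$, the polynomial $\varpi(x^2)$ has at most $\kappa\rho_{\mathbf K}(p)$ roots, all simple. Since $0<|\varpi(i^2)|\leq e^L$, the $p$-adic valuation of the product in \eqref{eq:div} is at most $\kappa\rho_{\mathbf K}(p)\bigl(k_1/(p-1)+L\bigr)$. That of $E^\kappa$ is at least $\kappa\bigl(2(k_1-k_0)/p-1\bigr)$. Summing over $n^{1/4}<p\leq n^{1/2}$ and using \eqref{eq:primes}, we obtain
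\[
\log|\Delta|\geq\bigl(\tfrac14-o(1)\bigr)\kappa k_1\log n,
\]
a contradiction.

So $\varpi=cY-j^2$, where $c$ is a square prime to the integer $j\geq0$. The integers $\varpi(i^2)$ are prime to $c$, so $c^{k_1-k_0}$ divides $\Delta$, and $c=1$. If $j<k_0$, then $0<\varpi(i^2)\leq i^2$ in \eqref{eq:div}, whence $|\Delta|\geq4^{k_1-k_0}$, which is absurd. So $j\geq k_0$. Furthermore $|\Delta\,\Xi(j^2)|/E=|U((Q/\varpi)P_{k_1})|\leq L^{k_1}$, which forces $j\leq nL$.

Suppose finally that $\varpi^2$ divides $Q$. Let $l=\lfloor m/4\rfloor$, and define $f\in\QQ[Y]$ by
\[
f(x^2)=u(x)+u(-x),\qquad u(x)=(x+j)^2\binom{x-j+l}{2l+1}.
\]
Then $f$ has degree at most $l+1$, takes integer values at squares, and satisfies $f(j^2)=0$ and $f'(j^2)=\pm2j\,l!^2/(2l+1)!$. So $U(f\,(Q/\varpi^2)P_{k_0})=f'(j^2)\Delta$ is a nonzero integer of absolute value at most $4^{-l}e^{o(n)}$, which is absurd.
\end{proof}

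By Lemmas \ref{lem:Q} and \ref{lem:zeros}, there are rational numbers $b_j$, equal to zero unless $j\in J$ or $1\leq j<k_0$, such that
\begin{equation}\label{eq:b}
U(f)=\sum_jb_jf(j^2)\qquad\text{for }f\in Y\CC[Y],\ \deg f\leq m .
\end{equation}
For $j\in J$, taking $f=P_{k_0}Q/(Y-j^2)$ shows that $b_j$ is a quotient of two integers of size $e^{o(n)}$. For $j<k_0$, take $f=\sum_{k=j}^{k_0-1}(-1)^{k-j}\binom{2k}{k-j}P_k$, which equals $1$ at $j^2$ and $0$ at the other squares less than $k_0^2$. Since $|P_k(Y)|\leq|Y|L^{k_0}$ for $k\leq k_0$ and $|Y|\leq(nL)^2$, we find again that $|b_j|\leq e^{o(n)}$. The same choice of $f$ shows that all the $b_j$ are integers if those with $j\in J$ are.

\subsection{Proof of Theorem \ref{thm:structure}}\label{sub:compare}
Consider the meromorphic functions
\[
F(u)=\sum_\eta c_\eta\frac{\eta u}{1-\eta u},\qquad R(u)=\sum_jb_j\frac{j^2u}{1-j^2u}.
\]
By \eqref{eq:b}, $F-R=O(u^{m+1})$. Using Corollary \ref{cor:roots}, choose $\Lambda$ between $\log n$ and $L$ such that at most $k_0$ formal roots satisfy $|\eta|\geq\Lambda^2/100$. Let $\mathcal P$ be the set of points $1/\eta$, and $1/j^2$ with $b_j\neq0$, which lie in the disc $|u|\leq100\Lambda^{-2}$. It has at most $3k_0$ elements, all of modulus at least $n^{-3}$.

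The function $(F-R)\prod_{p\in\mathcal P}(u-p)$ is holomorphic and bounded by $e^{o(n)}$ for $|u|\leq50\Lambda^{-2}$. Since $n^{Ck_0}=e^{o(n)}$, the Schwarz lemma gives
\begin{equation}\label{eq:schwarz}
|F(u)-R(u)|\leq(\Lambda^2|u|/10)^m\qquad\text{if }|u|\leq2\Lambda^{-2}\text{ and }\mathrm{dist}(u,\mathcal P)\geq n^{-20}.
\end{equation}

For each integer $k$ with $\Lambda<k\leq nL$, choose a circle $\gamma_k$ with center $k^{-2}$ and radius between $n^{-7}/2$ and $n^{-7}$, at distance at least $n^{-11}$ from the points $a^2p$, where $a\leq n^2$ and $p\in\mathcal P$. Then \eqref{eq:schwarz} applies to $u/a^2$ for all $u\in\gamma_k$ and all $a\geq1$. These circles bound disjoint discs, and $\gamma_k$ encloses no point $(a/j)^2$ with $j\leq nL$ other than its center.

Integrating $(F-R)\,du/u$ over $\gamma_j$, we find that $b_j$ is within $5^{-m}$ of the integer $\sum c_\eta$, where the sum is over the $\eta$ with $1/\eta$ inside $\gamma_j$. For $j\in J$, the denominator of $b_j$ is $e^{o(n)}$, so $b_j$ equals this integer. Hence all the $b_j$ are integers, and equality holds for every $j>\Lambda$. By Corollary \ref{cor:roots},
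\begin{equation}\label{eq:bj}
\sum_{j>\Lambda}j|b_j|\leq nL .
\end{equation}
Put $e_k=\sum_{a\geq1}b_{ak}$, so that $\omega=\prod_k\varphi_k^{e_k}=\prod_j\varphi_1(jz)^{b_j}$. Then \eqref{eq:b} says that $\omega=g+O(z^{n+2})$.

By M\"obius inversion, $\sum_aF(u/a^2)=\sum_\lambda\lambda u/(1-\lambda u)$. Integrating $\sum_a(F-R)(u/a^2)\,du/u$ over $\gamma_k$, we see that $e_k$ is the number of $\lambda$ with $1/\lambda$ inside $\gamma_k$. So $e_k\geq0$ for $k>\Lambda$. Together with \eqref{eq:bj}, this proves a).

Let $R_0$ be the sum of the terms of $R$ with $j\leq\Lambda$. Choose a circle centered at $0$, of radius between $\Lambda^{-2}/4$ and $\Lambda^{-2}/2$, at distance at least $n^{-2}$ from $\mathcal P$. The mean of $|\eta u/(1-\eta u)|$ on it is at most $C\min(1,|\eta|)\log n$, and similarly for the terms of $R-R_0$. By Corollary \ref{cor:roots}, \eqref{eq:schwarz} and \eqref{eq:bj}, the mean of $|R_0|$ is at most $nL$. Since $R_0$ has no pole inside this circle, Cauchy's inequality gives
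\[
\Bigl|\sum_{j\leq\Lambda}b_jj^{2i}\Bigr|\leq nL\,(2\Lambda)^{2i}\qquad(i\geq1).
\]
By Cramer's rule, $|b_j|\leq e^L$ for $j\leq\Lambda$. It also follows that $|\sum_{j\leq\Lambda}b_j\log\varphi_1(jz)|\leq nL$ for $|z|\leq1/\Lambda$. By \eqref{eq:bj}, the indices $j>\Lambda$ contribute at most $nL$ to each $e_k$. This proves b). \qed

\section{Fano manifolds with the cohomology ring of $\PP^n$}

\begin{thm}\label{thm:main}
There is an integer $n_0$ such that every Fano manifold $X$ of even dimension $n\geq n_0$ with $H^*(X;\ZZ)\simeq H^*(\PP^n;\ZZ)$ as graded rings is isomorphic to $\PP^n$.
\end{thm}

We keep the notation of Theorem \ref{thm:structure}. If $\omega$ were a nonempty product of functions $\varphi_k$ with $k\geq3$, the coefficients of $\Psi_\omega$ would be strictly increasing, and \eqref{eq:sign} would fail. The difficulty comes from the negative exponents. We first bound the orders $k$ which occur (\S\ref{sub:orders}). We then show that there is almost no negative exponent (\S\ref{sub:poles}), and we conclude in \S\ref{sub:end}.

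\subsection{Roots of unity of large order}\label{sub:orders}

\begin{prop}\label{prop:orders}
We have $e_k=0$ for $k>L$.
\end{prop}

\begin{proof}
Fix $A$ with $\Lambda\leq A\leq L$ such that the two bounds $nL$ in Theorem \ref{thm:structure} are at most $nA$. The series $\Psi_\omega$ is the product of $\Psi_{\omega_0}$ and of at most $nA$ elementary factors \eqref{eq:psi}. Suppose that $e_k\neq0$ for some $k\geq A^{20}$. Then the largest value $\beta_+$ of $\beta$ among these factors is at least $A^{39}$.

Call a factor \emph{steep} if $\beta\geq4A^4$. Its angle is then at most $CA^{-2}$, so the number of steep factors is at most $CA^{-2}\sum_{k>\Lambda}ke_k=o(n)$. Write
\[
\frac{\Psi_\omega}{1+y}=S\cdot G\cdot\prod_{\text{steep}}\Bigl(1+(\beta-2\alpha)y+\frac{(\beta-\alpha)^2y^2}{1-\beta y}\Bigr),\qquad G=\frac{\Psi_{\omega_0}}{1+y}\prod_{\text{steep}}\frac1{1-y/\beta},
\]
where $S$ is the product of the factors which are not steep. We have $S(A^{-6})=e^{o(n)}$, so $0\leq[y^i]S\leq e^{o(n)}A^{6i}$. The function $\log\Psi_{\omega_0}$ vanishes at $0$ and is bounded by $3nA$ for $|y|\leq A^{-2}/20$. Hence $|\log G|=o(n)$ for $|y|\leq A^{-4}$.

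Expanding the product, we express the coefficient of $y^m$ as a combination, with nonnegative weights, of the numbers
\[
c(I,j)=[y^j]\ G\prod_{i\in I}(1-\beta_iy)^{-1},
\]
where $j\leq m$ and $I$ is a set of steep factors. We claim that
\begin{equation}\label{eq:pos}
c(I,j)\geq\bigl(\tfrac12\max_{i\in I}\beta_i\bigr)^j\qquad\text{if }I\neq\emptyset\text{ and }j\geq m/4 .
\end{equation}
Indeed, let $G_j$ be the Taylor polynomial of $G$ of degree $j$. For $|y|\leq A^{-4}/2$, we have $|G-G_j|\leq2^{-j}e^{o(n)}<|G|$. So the monic real polynomial $f(x)=x^{|I|-1+j}G_j(1/x)$ has all its roots in the disc $|x|<2A^4$. It is therefore a combination of powers of $x-2A^4$ with nonnegative coefficients. Now $c(I,j)$ is the divided difference of $f$ at the nodes $\beta_i$, $i\in I$. The divided differences of the powers of $x-2A^4$ are complete symmetric functions of the numbers $\beta_i-2A^4\geq\beta_i/2$, and \eqref{eq:pos} follows.

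The terms covered by \eqref{eq:pos} thus contribute at least $(\beta_+/2)^{m-2}$. For the other ones, $|c(I,j)|\leq e^{o(n)}2^mA^{4m}\beta_+^{m/4}$. The sum of all the weights is at most $e^{o(n)}A^{6m}(3\beta_+^2)^{o(n)}$. So these other terms contribute at most $A^{12m}\beta_+^{m/3}$ in absolute value. Since $\beta_+\geq A^{39}$, the coefficient of $y^m$ exceeds $1$, which contradicts \eqref{eq:sign}.
\end{proof}

\begin{lem}\label{lem:pp}
We have $e_k=0$ when $k=1$ and when $k$ is a prime power.
\end{lem}

\begin{proof}
Let $p$ be a prime with $L<p\leq n+1$. The functions $\varphi_k$, $2\leq k<p$, belong to $1+s\ZZ_{(p)}[[s]]$, and so does $g$. Hence the coefficient of $z^{p-1}$ in $e_1\log\varphi_1$ is $p$-integral. It equals $e_1B_{p-1}/((p-1)\,(p-1)!)$, so $p$ divides $e_1$ by the von Staudt--Clausen theorem. Since this holds for all these primes and $|e_1|\leq e^L$, we get $e_1=0$.

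Thus $\omega=\prod_i(1-v_is)^{\epsilon_i}$, with $\epsilon_i\in\frac12\ZZ\setminus\{0\}$ and $|\epsilon_i|\leq e^L$. Here the $v_i$ form a Galois stable set of at most $L$ numbers $-|1-\zeta|^{-2}$, where $\zeta\neq1$ is a root of unity of order at most $L$. The logarithmic derivative of $g$ with respect to $s$ has integer coefficients, so $\sum_i\epsilon_iv_i^l\in\ZZ$ for $1\leq l\leq m$. The $1/v_i$ are algebraic integers. Hence, for each $i$ and for $l=\lfloor m/2\rfloor$, the number
\[
\epsilon_iv_i^l\prod_{j\neq i}(1-v_i/v_j)
\]
is a nonzero algebraic integer of $\QQ(v_i)$. If $\zeta$ has prime power order, the norm of $v_i$ has absolute value at most $1/2$. The norm of the above number is then at most $2^{-l}e^L<1$ in absolute value, which is absurd.
\end{proof}

\subsection{Negative exponents}\label{sub:poles}
Put $v=1/s$, and view $g$ and $\omega$ as functions of $v$. Let
\[
T=v^mg,\qquad\Theta=v^m\omega=v^{e_0}\prod_{k\geq6}\chi_k(v)^{e_k},
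\]
where $e_0\in\ZZ$ and $\chi_k$ is the minimal polynomial of $-|1-e^{2\pi i/k}|^{-2}$. By Lemma \ref{lem:pp}, the $\chi_k$ which occur are monic with integer coefficients. So $\Theta$ has an integral Laurent expansion at infinity, whose polynomial part is the monic polynomial $T$ of degree $m$.

The rational function $\Theta$ has degree at most $e^L$. It has $N\leq L$ distinct zeros and poles in $\CC$. They lie in $[-L,0]$, at mutual distances at least $1/L$.

\begin{prop}\label{prop:poles}
The number $M$ of poles of $\Theta$ in $\CC$, counted with multiplicity, is at most $L$.
\end{prop}

\begin{proof}
We may assume that $M\geq1$. We will enclose the poles in a compact set of logarithmic capacity less than $1$, outside of which $\Theta-T$ is not too large, and then follow P\'olya's classical argument.

1) Let $a$ be the monic polynomial of degree $N$ which vanishes at the zeros and poles of $\Theta$. Put $b=a\Theta'/\Theta$ and $w=aT'-bT$. Since $T-\Theta=O(1/v)$, the polynomial $w$ has degree at most $N-2$. So it is determined by $a$, $b$ and the $N$ lowest coefficients of $T$. We have $T=t^{m-d/2}(1-t)\mathcal H(t)$ with $v=t/(1-t)^2$, and Proposition \ref{prop:small} shows that these coefficients are at most $e^L$ in absolute value. Hence $\|w\|\leq e^L$. Since $\Theta'/\Theta$ has a nonzero integer residue at each zero of $a$, it follows that on $\CC$,
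\[
|w/a|\leq e^L\bigl(|\Theta'/\Theta|+(1+|v|^2)^{-1}\bigr).
\]
On a regular level curve $|\Theta|=B$, the integral of $|\Theta'/\Theta|$ is $2\pi\deg\Theta$, and the spherical length of the curve is at most $C\deg\Theta$ by Crofton's formula. As $(T/\Theta)'=w/(a\Theta)$, we can choose such a level, with $1\leq B\leq e^L$, whose image under $T/\Theta$ has total length at most $1/2$.

Let $\Omega$ be the connected component of $\{|\Theta|>B\}$ containing $\infty$. The function $T/\Theta$ is holomorphic near $\overline\Omega$ and equals $1$ at $\infty$. The image of $\overline\Omega$ is compact and connected, and its boundary lies in the image of $\partial\Omega$. So it has diameter at most $1/2$. In particular, $\Omega$ contains no finite pole of $\Theta$. Moreover $|T|\leq2B$ on $\partial\Omega$, hence on $\CC\setminus\Omega$. The Green function of $\Omega$ with pole at $\infty$ is $g_\Omega=\frac1m\log(|\Theta|/B)$.

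2) We now enlarge $\Omega$. Near $\infty$, consider the coordinate $\xi=\frac1m\log\Theta=\log v+O(1/v)$. For each $\theta\in\RR/2\pi\ZZ$, follow the trajectory $\mathrm{Im}\,\xi=\theta$ from $\infty$ in the direction of decreasing $|\Theta|$. It either runs into a zero of $b$ or tends to a zero of $\Theta$. A zero of $b$ of multiplicity $j$ is reached by at most $j+1$ trajectories, so the first case occurs for fewer than $2N$ values of $\theta$. Let $I$ be an open interval of length $\pi/N$ avoiding these values. The corresponding trajectories sweep out a domain $\Sigma$, which $\xi$ maps biholomorphically onto the strip $\RR+iI$.

The domain $\Omega'=\Omega\cup\Sigma$ contains no finite pole of $\Theta$, and $|\Theta|\leq B$ on its boundary. So $|\Theta-T|\leq3B$ on $\Omega'$. Its Green function satisfies $g_{\Omega'}\geq\max(0,\mathrm{Re}\,\xi-\frac1m\log B)$ on $\Sigma$. By the mean value property on discs of radius $\pi/4N$, we have $g_{\Omega'}\geq1/4N$ on the middle half of the arc $\Sigma\cap\partial\Omega$. This half has harmonic measure $1/4N$ in $\Omega$, seen from $\infty$. So the nonnegative harmonic function $g_{\Omega'}-g_\Omega$ is at least $1/16N^2$ at $\infty$. In other words,
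\[
\capa(\CC\setminus\Omega')\leq B^{1/m}e^{-1/16N^2}.
\]

3) Let $K$ be the union of the connected components of $\CC\setminus\Omega'$ which contain a pole. By the maximum principle, $|\Theta-T|\leq3B$ outside $K$. A general descending trajectory issued from a finite pole meets neither $\Omega$ nor $\Sigma$, and it ends at a zero of $\Theta$. So every component of $K$ has diameter at least $1/L$. It also has diameter at most $4\capa K\leq4$.

At distance $\delta$ from a continuum of diameter $\delta_0$, the Green function of its complement is at most $C\sqrt{\delta/\delta_0}$. Since $\log B\leq L$, we can thus choose $\delta$ with $1/L\leq\delta\leq1$ such that the closed $2\delta$-neighborhood $K'$ of $K$ has capacity at most $e^{-1/32N^2}$. Let $x_1,\dots,x_M$ be points within $\delta$ of $K$. The average of the uniform probability measures on the circles of radius $\delta$ around them is supported on $K'$, and computing its energy gives
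\[
\prod_{i\neq j}|x_i-x_j|\leq\delta^{-M}(\capa K')^{M^2}.
\]
Write $\Theta-T=\sum_{i\geq0}u_iv^{-i-1}$. The $u_i$ are integers, and $\det(u_{i+j})_{0\leq i,j<M}\neq0$ by Kronecker's theorem. Using a square grid, choose a contour $\gamma$ of length at most $L$ which surrounds $K$ and stays within $\delta$ of it. Then
\[
1\leq|\det(u_{i+j})|\leq\int_{\gamma^M}\prod_{i\neq j}|x_i-x_j|\prod_i|(\Theta-T)(x_i)\,dx_i|\leq e^{LM-M^2/32N^2},
\]
and so $M\leq L$.
\end{proof}

\begin{lem}\label{lem:six}
We have $e_k\geq0$ for every $k>6$.
\end{lem}

\begin{proof}
Suppose that $e_l<0$ with $l>6$. Then $l\geq10$ and $l$ is not a prime power. Let $\zeta=e^{2\pi i/l}$, $\tau=|1-\zeta|<0.62$ and $v_0=-\tau^{-2}$. We claim that for every $k\geq6$ which is neither $l$ nor a prime power,
\begin{equation}\label{eq:cyc}
|\chi_k(v_0)|\geq1.1^{\deg\chi_k}.
\end{equation}
We have $|\chi_k(v_0)|=|\Phi_k(\zeta)|\,\tau^{-\deg\Phi_k}$. In the product $\Phi_k(t)=\prod_{j\mid k}(1-t^j)^{\mu(k/j)}$, the factors with $l\mid j$, if any, multiply to $\Phi_{k/l}(t^l)$, whose value at $\zeta$ is at least $1$. For the other ones, $\tau\leq|1-\zeta^j|\leq2$. If $k$ has $\kappa$ prime divisors, it follows that
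\[
|\Phi_k(\zeta)|\geq(\tau/2)^{2^{\kappa-1}}\geq\tau^{2.5\cdot2^{\kappa-1}}.
\]
Unless $k\in\{6,10,12,30\}$, we have $\deg\Phi_k\geq3\cdot2^{\kappa-1}$, so $|\chi_k(v_0)|\geq\tau^{-\deg\chi_k/3}$ and \eqref{eq:cyc} holds.

In the four remaining cases, the roots of $\chi_k$ lie in $[-1,0]$, except for $-2.618\ldots$, $-3.732\ldots$ and $-22.88\ldots$, which are roots of $\chi_{10}$, $\chi_{12}$ and $\chi_{30}$ respectively. These are the values of $v_0$ for $l=10,12,30$. For the other values of $l$, we have $v_0\in[-20,-5]$ or $v_0<-27$. So $v_0$ is at distance at least $1.1$ from every root of $\chi_k$, and the claim follows.

Write $\Theta=\Theta_+/\Theta_-$ with $\Theta_\pm$ monic and coprime. By \eqref{eq:cyc} and since $|v_0|>2$, we have $|\Theta_+(v_0)|\geq1.1^m$. On the other hand, $\Theta_+(v_0)$ is the value at $v_0$ of the polynomial $\Theta_-\cdot(\Theta-T)$. By Proposition \ref{prop:poles} and its proof, this polynomial is bounded by $e^L$ on a circle of radius $L$ enclosing $K$. This is a contradiction.
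\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sub:end}
Put $l=\max(0,-e_6)$. We have shown that $l\leq L$ and that $\omega\varphi_6^l$ is a product of $q\geq0$ functions $\varphi_k$ with $6\leq k\leq L$. If $l>0$, all these $k$ are at least $10$. With $\beta_6=7+4\sqrt3<14$, we have
\[
\Psi_{\varphi_6}^{-1}=(1-\beta_6y)\cdot\frac{1-y/\beta_6}{(1-3y)^2},
\]
and the second factor has strictly increasing coefficients.

Suppose first that $q\geq\max(l,1)$. For $k\geq10$, the elementary factor $\psi_{2\pi/k}$ has $\alpha>9$. Each of its coefficients is at least $20$ times the previous one, so $(1-\beta_6y)\psi_{2\pi/k}$ has nonnegative coefficients. Hence $\Psi_\omega$ is a product of series with constant term $1$ and nonnegative coefficients, one of which has strictly increasing coefficients. So the coefficients of $\Psi_\omega$ are strictly increasing. The alternating sum \eqref{eq:sign} is then negative for $m$ odd and greater than $1$ for $m$ even, a contradiction.

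Suppose next that $q<l$. Then $\Psi_\omega/(1+y)$ is a rational function of degree at most $L$, with a pole at $1/3$. Its zeros and poles other than $-1$ lie in $[1/L,L]$, at mutual distances at least $1/L$. Let $y_1\leq1/3$ be the smallest positive pole, and let $\sum_{i=0}^{j-1}c_i(1-y/y_1)^{i-j}$ be the principal part there. Then $|c_0|\geq e^{-L}$ and $|c_i/c_0|\leq L^i$. Since $j\leq L$, the term $i=0$ dominates in the coefficient of $y^m$. So this pole contributes at least $e^{-L}y_1^{-m}$ in absolute value, while the other poles contribute at most $e^Ly_1^{-m}(1+1/L)^{-m}$. This contradicts \eqref{eq:sign} again.

Therefore $q=l=0$, that is, $\omega=1$. Since $g=\omega+O(s^{m+1})$ and $g$ has degree at most $m$ in $s$, we conclude that $g=1$. Hence $X\simeq\PP^n$. \qed

\section{Complements}

\subsection{Completions of homology cells}
The following reduction goes back to Fujita \cite{Fu}.

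\begin{cor}\label{cor:cell}
Let $X$ be a connected compact K\"ahler manifold of dimension $n>n_0$, and let $D\subset X$ be a smooth divisor such that $X\setminus D$ is $\ZZ$-acyclic. Then $X\simeq\PP^n$ and $D$ is a hyperplane.
\end{cor}

\begin{proof}
We have $H^i(X,D;\ZZ)=0$ for $i<2n$. So $H^{2n-1}(X;\ZZ)=0$, and the restriction $H^i(X;\ZZ)\to H^i(D;\ZZ)$ is bijective for $i\leq2n-2$. By Poincar\'e duality, $H^1(X;\ZZ)=0$ and the Gysin maps $H^i(D;\ZZ)\to H^{i+2}(X;\ZZ)$ are bijective for $i\geq0$. Hence $X$ and $D$ have the cohomology rings of $\PP^n$ and $\PP^{n-1}$, both generated by the class of $D$.

In particular $D$ is ample, and $-K_X=rD$ for some $r\in\ZZ$. Since $h^{n,0}(X)=h^{n-1,0}(D)=0$, we have $r\geq2$. So $X$ and $D$ are Fano manifolds, and Theorem \ref{thm:main} applies to one of them. In both cases $r=n+1$, and we conclude by \cite{KO}.
\end{proof}

\subsection{Real varieties with minimal topology}

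\begin{cor}\label{cor:real}
The following hold:

1) Let $V$ be a smooth projective real variety of even dimension $n\geq n_0$ such that $V(\CC)$ has the integral cohomology ring of $\PP^n$. If $V_\CC$ is uniruled, for instance if $V$ is rational, then $V\simeq\PP^n_\RR$.

2) Let $S$ be a smooth real variety of dimension $n>n_0$ such that $S(\CC)$ is $\ZZ$-acyclic. If $S$ has a smooth projective completion whose boundary is a smooth divisor, then $S\simeq\mathbb A^n_\RR$.
\end{cor}

\begin{proof}
A uniruled projective manifold with $b_2=1$ is Fano. By Theorem \ref{thm:main} and Corollary \ref{cor:cell}, the variety $V$ and the completion of $S$ are thus Severi--Brauer varieties. Such a variety over $\RR$ is trivial if its dimension is even, or if it contains a hyperplane defined over $\RR$.
\end{proof}

\subsection{The remaining cases}\label{sub:odd}
The parity of $n$ plays no essential role in Theorem \ref{thm:structure}. But for odd $n$ there is no substitute for \eqref{eq:sign} involving only the Pontryagin classes. When $K_X$ is ample, the equation \eqref{eq:sign} is still available in even dimension, but the Hilbert polynomial is no longer controlled at small integers by Kodaira vanishing.

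\begin{question}
Is every compact K\"ahler manifold of sufficiently large dimension with the integral cohomology ring of $\PP^n$ isomorphic to $\PP^n$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AI} F. Ambro and A. Ito, \emph{Successive minima of line bundles}, Adv. Math. \textbf{365} (2020), arXiv:1901.09341.

\bibitem{Ba} F. Balla\"y, \emph{Lower bounds for Seshadri constants via successive minima of line bundles}, arXiv:2203.07149.

\bibitem{CT} Cureton and J. Thorner, \emph{A quasi-Riemann hypothesis for Dedekind zeta functions}, preprint, hexagon:2610.00200v2 (2026).

\bibitem{De} O. Debarre, \emph{Cohomological characterizations of the complex projective space}, arXiv:1512.04321.

\bibitem{DM} A. Dubouloz and F. Mangolte, \emph{Fake real planes: exotic affine algebraic models of $\RR^2$}, Selecta Math. \textbf{23} (2017), arXiv:1507.01574.

\bibitem{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995), 193--219.

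\bibitem{FSW} C. Frei, E. Sofos and M. Widmer, \emph{Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields}, arXiv:2610.18491.

\bibitem{Fu} T. Fujita, \emph{On topological characterizations of complex projective spaces and affine linear spaces}, Proc. Japan Acad. Ser. A \textbf{56} (1980), 231--234.

\bibitem{GL} L. Ghidelli and J. Lacini, \emph{Logarithmic bounds on Fujita's conjecture}, Proc. Lond. Math. Soc. \textbf{128} (2024).

\bibitem{HY} N. Hara and K.-i. Yoshida, \emph{A generalization of tight closure and multiplier ideals}, Trans. Amer. Math. Soc. \textbf{355} (2003), 3143--3174.

\bibitem{He} S. Helmke, \emph{On Fujita's conjecture}, Duke Math. J. \textbf{88} (1997), 201--216.

\bibitem{HK} F. Hirzebruch and K. Kodaira, \emph{On the complex projective spaces}, J. Math. Pures Appl. \textbf{36} (1957), 201--216.

\bibitem{KO} S. Kobayashi and T. Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. \textbf{13} (1973), 31--47.

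\bibitem{LO} J. C. Lagarias and A. M. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, Algebraic number fields (Durham, 1975), Academic Press, 1977, 409--464.

\bibitem{LP} P. Li and T. Peternell, \emph{Compactification of homology cells, Fujita's conjectures and the complex projective space}, arXiv:2502.01072.

\bibitem{LW} A. Libgober and J. Wood, \emph{Uniqueness of the complex structure on K\"ahler manifolds of certain homotopy types}, J. Differential Geom. \textbf{32} (1990), 139--154.

\bibitem{Liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem{MS} M. Musta\c{t}\u{a} and K. Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. \textbf{358} (2014), 861--878.

\bibitem{OAI} OpenAI, \emph{The Quasi-Riemann Hypothesis: a zero-free half-plane $\mathrm{Re}\,s>7/8$}, preprint (2026), github.com/openai/math.

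\bibitem{Yau} S.-T. Yau, \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. U.S.A. \textbf{74} (1977), 1798--1799.

\end{thebibliography}

\end{document}
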